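\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{lst}{Luo--Sarnak Theorem}
\newtheorem*{ssc}{Sarnak--Schmutz Conjectures}
\newtheorem*{mt}{Main Theorem}
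\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Trace sets of approximate lattices]{Trace sets of approximate lattices and the conjectures of Sarnak and Schmutz}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Approximate lattices, Meyer sets, Borel density, trace sets, arithmeticity}
\subjclass[2020]{Primary: 22E40; Secondary: 20H10, 11F06, 52C23}

\begin{abstract}
We determine which approximate lattices in $\SL_2$ over a local field of characteristic zero have few traces. The traces of an arithmetic approximate lattice lie in finitely many Meyer sets and thus grow linearly. In all other cases the growth exponent is strictly larger than one. For lattices this proves the conjectures of Sarnak and Schmutz, including the cocompact case, with a power gain. The proof exploits congruences between traces modulo ideals whose norm is larger than would be possible in an arithmetic group.
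\end{abstract}

\maketitle

\section{Introduction}

Bj\"orklund, Hartnick and Stulemeijer \cite{BHS} extended Borel's density theorem from lattices to approximate lattices. Their theorem implies that a non-constant polynomial takes infinitely many values on an approximate lattice, but it does not say how many. For the trace on $\SL_2(\bR)$ this is a classical question, because traces encode the lengths of closed geodesics. A subset of $\bR$ is said to have \emph{bounded clustering} if its intersections with unit intervals have bounded cardinality. The following was observed in \cite{LS}.

\begin{lst}
The trace set of an arithmetic lattice in $\SL_2(\bR)$ has bounded clustering.
\end{lst}

From the viewpoint of aperiodic order, the reason is that the trace set lies in finitely many cut-and-project sets. By a theorem of Meyer \cite{Meyer}, cut-and-project sets account for all approximate lattices in $\bR$. One may therefore expect that a lattice has few traces only if it has an arithmetic origin. Sarnak \cite{Sarnak} and Schmutz \cite{Schmutz} made this precise.

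\begin{ssc}
A lattice $\Gamma<\SL_2(\bR)$ is arithmetic if its trace set has bounded clustering (Sarnak), and even if it has only $O(T)$ distinct traces in $[-T,T]$ (Schmutz).
\end{ssc}

We prove a stronger statement, for approximate lattices over all local fields of characteristic zero and for all linear forms. Let $k$ be such a field. We use the normalized absolute value $|\cdot|$, which for $k=\bC$ is the square of the usual one. For $P\subset \SL_2(k)$ we put
\[
P_T:=\{g\in P \mid \|g\|\le T\},\qquad \text{where } \|g\|:=\max_{i,j}|g_{ij}|.
\]
With this normalization a lattice has about $T^2$ elements of norm at most $T$, and a Meyer set in $k$ has about $T$ elements of absolute value at most $T$. Approximate lattices and their arithmeticity are defined in Section \ref{SecPrelim}.

\begin{mt}
Let $k$ be a local field of characteristic zero and let $\Lambda\subset\SL_2(k)$ be an approximate lattice.
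\begin{enumerate}[(i)]
\item If $\Lambda$ is arithmetic, then for every $n$ the set $\tr(\Lambda^n)$ is contained in a finite union of Meyer sets of $k$.
\item If $\Lambda$ is not arithmetic, then for every non-zero linear form $f$ on $M_2(k)$ there is $\eps>0$ such that
\[
\#f\big((\Lambda^4)_T\big)\ \ge\ T^{1+\eps}\qquad\text{for all sufficiently large } T.
\]
\end{enumerate}
\end{mt}

For a lattice we have $\Lambda^4=\Lambda$, so the choice $f=\tr$ proves both conjectures, as well as their analogues for Kleinian and $p$-adic lattices (Corollary \ref{CorLattices}). In geometric terms, a non-arithmetic hyperbolic surface of finite area has at least $e^{(1/2+\eps)L}$ distinct lengths of closed geodesics up to $L$, whereas an arithmetic one has $O(e^{L/2})$.

Earlier work on these conjectures concerns mainly groups with cusps. Building on Schmutz's approach, Geninska and Leuzinger \cite{GL} proved Sarnak's conjecture for non-uniform Fuchsian lattices. Hao extended this to non-uniform Kleinian lattices \cite{Hao1}, and in \cite{Hao2} treated Schmutz's conjecture for non-uniform Fuchsian lattices and for generic closed surfaces. Bogachev \cite{Bogachev} recently proved the related positive trace gap conjecture, whose hypothesis is that the traces are uniformly separated. Growth exponents larger than one were predicted for certain triangle groups by Bogomolny and Schmit \cite{BS}. As far as we know, both conjectures above were open for cocompact lattices, and the power gain is new for non-uniform lattices as well. Part (i) of the Main Theorem is an adaptation of the Luo--Sarnak theorem, and the substance lies in Part (ii).

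Let us sketch the proof. By a theorem of Hrushovski \cite{Hru}, a non-arithmetic approximate lattice is commensurable to a lattice $\Gamma$. The arguments for groups with cusps rest on the arithmetic progressions $\tr(\gamma u^n)$ with $u$ unipotent. We use instead a hyperbolic element $a$, a power $b=a^m$, and the pairs
\[
\big(\tr(\gamma b),\ \tr(\gamma b^{-1})\big),\qquad \gamma\in\Gamma_T.
\]
By a divisor bound such a pair almost determines $\gamma$, so there are about $T^2$ pairs. On the other hand, modulo the ideal $\fq$ generated by a Chebyshev polynomial in $\tr a$, each entry of the pair determines the other. If traces are equidistributed modulo $\fq$, this is only possible if there are at least $T\sqrt{N\fq}$ distinct traces of size up to $T\|b\|$. In an arithmetic group the product formula gives $\sqrt{N\fq}\ll\|b\|$, and nothing is gained. A non-arithmetic group is unbounded at a second place, or has a transcendental trace, and then $\sqrt{N\fq}$ can be made larger than $\|b\|$ by a power.

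The equidistribution comes from the super-approximation theorem of Salehi Golsefidy \cite{SG}. That theorem does not cover all moduli, so we choose $a$ by a simple version of the affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS}.

Section \ref{SecPrelim} contains the definitions, the proof of Part (i) and some facts about lattices. In Section \ref{SecPairs} we study pairs of values and turn congruences into lower bounds. In Section \ref{SecMain} we prove Part (ii), first for transcendental and then for algebraic trace fields. Section \ref{SecVariants} contains the consequences for lattices. Two standard counting estimates are proved in Appendices \ref{AppCount} and \ref{AppDivisor}.

Throughout, $G:=\SL_2(k)$. We have $\|g^{-1}\|=\|g\|$ and $\|gh\|\le4\|g\|\|h\|$. The letters $c$ and $C$ denote positive constants which may change from line to line, and $T^{o(1)}$ refers to $T\to\infty$. Absolute values $|\cdot|_v$ on number fields are normalized so that the product formula holds.

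\section{Approximate lattices and arithmeticity}\label{SecPrelim}

\subsection{Approximate lattices}
A symmetric subset $\Lambda\subset G$ containing the identity is an \emph{approximate subgroup} if finitely many left translates of $\Lambda$ cover $\Lambda^2$. Two approximate subgroups are \emph{commensurable} if each is covered by finitely many left translates of the other. The elements $x$ for which $x\Lambda x^{-1}$ is commensurable to $\Lambda$ form a group. This group contains $\Lambda$ and depends only on the commensurability class of $\Lambda$.

We will use the following observation. If a set is covered by finitely many left translates of each of two approximate subgroups $\Lambda_1$ and $\Lambda_2$, then it is covered by finitely many left translates of $\Lambda_1^2\cap\Lambda_2^2$. To see this, pick a point in each non-empty intersection of two of the given translates.

Following \cite{Hru}, an \emph{approximate lattice} is a uniformly discrete approximate subgroup $\Lambda$ such that $G=\Lambda D$ for a Borel set $D$ of finite Haar measure. This includes the uniform and the strong approximate lattices of \cite{BH, BHS}; see \cite{Machado}. A subgroup is an approximate lattice if and only if it is a lattice. By a \emph{Meyer set} in $k$ we mean a cocompact, uniformly discrete approximate subgroup of $(k,+)$.

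\subsection{Arithmetic approximate lattices}
Let $F$ be a number field with a place $v_0$ such that $F_{v_0}=k$. Let $A\subset M_2(k)$ be a quaternion algebra over $F$ which spans $M_2(k)$ over $k$, and let $A^1:=A\cap G$. Given a compact symmetric identity neighbourhood $W$ in the restricted product of the groups $A^1(F_v)$, $v\ne v_0$, we obtain the cut-and-project set
\[
\Lambda(A,W):=\{\gamma\in A^1\mid \gamma\in W\}\subset G.
\]

\begin{definition}
An approximate lattice in $G$ is \emph{arithmetic} if it is commensurable to a set of the form $\Lambda(A,W)$.
\end{definition}

For lattices this is the usual notion. We rely on the following special case of \cite[Thm.~7.4]{Hru}.

\begin{theorem}[Hrushovski]\label{ThmHru}
An approximate lattice in $G$ is arithmetic or commensurable to a lattice.
\end{theorem}

\begin{proof}[Proof of Part (i) of the Main Theorem]
Suppose that $\Lambda$ is commensurable to $\Lambda_0=\Lambda(A,W)$. Then $\Lambda^n$ is covered by finitely many sets $x\Lambda_0$ with $x\in\Lambda^n\Lambda_0$. Each such $x$ commensurates $\Lambda_0$, so finitely many translates of $X:=\Lambda_0^2\cap x^{-1}\Lambda_0^2x$ cover $\Lambda_0$.

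The set $\Lambda_0$ contains a regular model set, which is a strong approximate lattice \cite{BHP}. By Borel density \cite{BHS}, $\Lambda_0$ is Zariski dense, and hence so is $X$. Thus $X$ contains an $F$-basis of $A$, and conjugation by $x$ preserves $A$. By the Skolem--Noether theorem $x=\lambda y$ with $\lambda\in k^\times$ and $y\in A^\times$.

Now $\tr(y\Lambda_0)$ is a subset of $F$ which is bounded in the adeles away from $v_0$. It therefore lies in a cut-and-project subset of $k$ for the lattice $F$ in the adeles, and this is a Meyer set. The same then holds for $\tr(x\Lambda_0)=\lambda\tr(y\Lambda_0)$.
\end{proof}

\subsection{Lattices}\label{SecLattices}
Let $\Gamma<G$ be a torsion-free lattice. It is finitely generated and Zariski dense, and it is cocompact if $k$ is non-archimedean. A non-trivial element of $\Gamma$ is either \emph{parabolic}, of trace $\pm2$, or \emph{hyperbolic}, with an eigenvalue $\theta$ such that $|\theta|>1$. We call a representation of $\Gamma$ into $\SL_2$ \emph{type-preserving} if it maps parabolic elements to matrices of trace $\pm2$. We need four standard facts.

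\begin{enumerate}[(L1)]
\item For large $T$ we have $cT^2\le\#\Gamma_T\le CT^2$ (see \cite{EM} for the non-uniform case).
\item A solvable subgroup of $\Gamma$ which contains a hyperbolic element is cyclic. It has $O(\log T)$ elements of norm at most $T$, uniformly in the subgroup, since $|\theta|$ is bounded away from $1$ on hyperbolic elements.
\item If $\sigma$ is a type-preserving representation over a local field, then $\|\sigma(\gamma)\|\le C\|\gamma\|^C$ for all $\gamma\in\Gamma$.
\item A type-preserving representation $\Gamma\to G$ which is sufficiently close to the inclusion is injective and maps hyperbolic elements to hyperbolic elements.
\end{enumerate}

For cocompact $\Gamma$, (L3) holds because word length is $O(1+\log\|\gamma\|)$. In general, cutting a geodesic where it enters and leaves the cusps writes $\gamma$ as a product of generators and elements of fixed cusp subgroups, say $\gamma=\gamma_1\cdots\gamma_r$ with $\sum\log(2\|\gamma_i\|+2)\le C\log(2\|\gamma\|+2)$. On cusp subgroups $\sigma$ grows polynomially, which gives (L3). For (L4) see \cite{Weil, Marden} in the archimedean case. In the non-archimedean case $\Gamma$ is a Schottky group \cite{Lubotzky}, and the ping-pong condition is open.

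\begin{lemma}[Faithful specialization]\label{LemSpecial}
Let $R\subset k$ be a finitely generated ring containing the entries of $\Gamma$. There is a ring homomorphism $R\to\overline{\bQ}$ which is injective on $\Gamma$ and maps hyperbolic elements of $\Gamma$ to matrices with distinct eigenvalues.
\end{lemma}

\begin{proof}
Write the fraction field of $R$ as $\bQ(t_1,\dots,t_d)(y)$, where the $t_i$ are algebraically independent and $y$ is algebraic over them. Move the $t_i$ to nearby algebraic elements of $k$. By the implicit function theorem, $y$ moves to a nearby root of the specialized minimal polynomial. This yields homomorphisms $R\to\overline\bQ\cap k$ arbitrarily close to the inclusion on generators. They are type-preserving on $\Gamma$, so (L4) applies.
\end{proof}

After passing to a subgroup of finite index, we may assume that the field $F\subset k$ generated by $\tr\Gamma$ does not shrink on further subgroups of finite index, and that $A:=F[\Gamma]$ is a quaternion algebra over $F$ \cite[Ch.~3]{MR}. We then say that $\Gamma$ is \emph{reduced}. The next lemma is Takeuchi's criterion \cite{Takeuchi}.

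\begin{lemma}\label{LemTakeuchi}
Let $\Gamma$ be reduced and non-arithmetic, and assume that $F$ is a number field. Let $v_0$ be the place induced by $F\subset k$. Then $F_{v_0}=k$, and there are a place $v\neq v_0$ and a hyperbolic element $a_0\in\Gamma$ with an eigenvalue $\theta$ such that $|\theta|_v>1$.
\end{lemma}

\begin{proof}
Let $k_0$ be the closure of $\bQ$ in $k$. By Borel density, $\Gamma$ is Zariski dense in $G$ viewed as a $k_0$-group. So its traces do not lie in a proper $k_0$-subspace of $k$, and $F_{v_0}=k$.

Suppose that $\Gamma$ is bounded at every place $v\ne v_0$. Then we can choose $W$ to contain the closure of $\Gamma$ and to be invariant under it. The set $\Lambda(A,W)$ is then uniformly discrete and $\Gamma$-invariant. Since $\Gamma$ has finite covolume, it is a finite union of cosets of $\Gamma$, so $\Gamma$ is arithmetic.

Hence $\Gamma$ is unbounded at some $v\ne v_0$. As $\Gamma$ contains a basis of $A$ and the trace form is non-degenerate, $\tr\Gamma$ is unbounded at $v$. Any $a_0$ with $|\tr a_0|_v$ large has the required properties.
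\end{proof}

\section{Pairs of values}\label{SecPairs}

In this section we fix a torsion-free lattice $\Gamma<G$ and a linear form $f(g)=\tr(Bg)$, where $0\neq B\in M_2(k)$. We call $a\in\Gamma$ \emph{admissible} if it is hyperbolic and, in case $B$ is singular, does not preserve the image of $B$.

\subsection{Two values almost determine an element}

\begin{proposition}\label{PropFibres}
Let $\eta>0$. For large $T$ one can remove at most $\eta T^2$ elements from $\Gamma_T$ so that, for every admissible $a\in\Gamma_T$, the fibres of
\[
\gamma\longmapsto\big(f(\gamma),f(\gamma a)\big)
\]
on the remaining set have at most $T^{o(1)}$ elements. The bound is uniform in $a$.
\end{proposition}

\begin{proof}
Assume first that $B$ is invertible. In this case we remove nothing. Apply Lemma \ref{LemSpecial} to a ring containing the entries of $\Gamma$, $B$ and $B^{-1}$. Specializing can only enlarge the fibres. We may thus assume that all these entries are $\cV$-integers of a fixed number field $F_0$, where $\cV$ is a fixed finite set of places. By (L3), the entries of elements of $\Gamma_T$ have height at most $T^C$.

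Let $\theta\ne\theta^{-1}$ be the eigenvalues of $a$. Let $P$ be the matrix formed by a non-zero column of $a-\theta^{-1}$ and a non-zero column of $a-\theta$. It diagonalizes $a$. The entries of
\[
g:=\det(P)\,P^{-1}B\gamma P
\]
are $\cV$-integers of $F_0(\theta)$ of height at most $T^C$, and
\[
g_{11}+g_{22}=\det(P)f(\gamma),\qquad \theta g_{11}+\theta^{-1}g_{22}=\det(P)f(\gamma a),\qquad \det g=\det(P)^2\det B.
\]
So $g_{11}$, $g_{22}$ and the product $g_{12}g_{21}$ are constant on each fibre.

If this product is non-zero, Lemma \ref{LemDivisor} leaves $T^{o(1)}$ possibilities for $g$, and hence for $\gamma$. If it is zero, then $B\gamma$ preserves one of the two eigenlines of $a$. If $B\gamma$ and $B\gamma'$ preserve the same eigenline, then so does $\gamma^{-1}\gamma'\in\Gamma_{4T^2}$. The stabilizer of this line in $\Gamma$ is solvable and contains $a$. By (L2) the fibre has $O(\log T)$ elements.

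Now let $B$ be singular, so that $f(g)=\varphi gw$ for a row vector $\varphi$ and a column vector $w$. Since $w$ and $aw$ are independent, the pair $(f(\gamma),f(\gamma a))$ determines $\varphi\gamma$. We remove those $\gamma$ with $\|\varphi\gamma\|<\delta T$.

The Cartan decomposition shows that the set $\{g\in G_{CT}\mid\|\varphi g\|\le C\delta T\}$ has measure at most $\eta(\delta)T^2$, where $\eta(\delta)\to0$ as $\delta\to0$. It contains a fixed right neighbourhood of each removed element. So at most $\eta T^2$ elements are removed if $\delta$ is small.

If $\varphi\gamma'=\varphi\gamma$, then $\gamma'\gamma^{-1}=1+sw'\varphi$ for some $s\in k$, where $w'$ is a fixed vector spanning $\ker\varphi$. From $\gamma'-\gamma=sw'\varphi\gamma$ we get $|s|\le C/\delta$. As $\Gamma$ is discrete, the fibres are bounded.
\end{proof}

\subsection{Congruences between values}
Define $u_j\in\bZ[x]$ by $u_0=0$, $u_1=1$ and $u_{j+1}=xu_j-u_{j-1}$. For $j\ge1$ the polynomial $u_j$ is monic of degree $j-1$, with the simple roots $2\cos(\pi i/j)$, $0<i<j$. In particular $u_j$ divides $u_{jl}$ for all $l$. Consecutive $u_j$ generate the unit ideal of $\bZ[x]$. By the Cayley--Hamilton theorem,
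\begin{equation}\label{Cheb}
a^j=u_j(\tr a)\,a-u_{j-1}(\tr a)\qquad(a\in\SL_2).
\end{equation}

The following estimate is the core of the proof.

\begin{proposition}[Congruences force many values]\label{PropKey}
Let $\Lambda'\subset\Gamma$ satisfy $\#\Lambda'_T\ge c_0T^2$ for large $T$, and let $R\subset k$ be a ring containing $f(\Gamma)$ and $\tr\Gamma$. Let $a\in\Gamma_T$ be admissible, let $b=a^m$ with $m\ge1$, and let $\fq$ be an ideal of $R$ containing $u_{2m}(\tr a)$.

Assume that each class modulo $\fq$ contains $f(\gamma b^{-1})$ for at most $T^2/Q$ elements $\gamma\in\Gamma_T$. Then
\[
\#\big(f(\Lambda'_Tb)\cup f(\Lambda'_Tb^{-1})\big)\ \ge\ T^{1-o(1)}\sqrt Q,
\]
uniformly in $a$, $m$, $\fq$ and $Q$.
\end{proposition}

\begin{proof}
Let $E$ be the set to be counted. For $r\in R/\fq$ let $E_r$ be its part in the class $r$. Since $a$ is hyperbolic, $b$ and $b^{-1}$ span the same plane in $M_2(k)$ as $1$ and $a$. By Proposition \ref{PropFibres} there is thus a set $X\subset\Lambda'_T$ with $\#X\ge c_0T^2/2$ on which the map $\gamma\mapsto(f(\gamma b^{-1}),f(\gamma b))$ has fibres of size at most $\Phi=T^{o(1)}$.

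Put $\tau=\tr a$. Applying \eqref{Cheb} to $\gamma b=\gamma b^{-1}a^{2m}$ gives
\[
f(\gamma b)=u_{2m}(\tau)f(\gamma b^{-1}a)-u_{2m-1}(\tau)f(\gamma b^{-1})\ \equiv\ \omega f(\gamma b^{-1})\pmod\fq,
\]
where $\omega:=-u_{2m-1}(\tau)$ is a unit modulo $\fq$.

Let $n_r$ be the number of $\gamma\in X$ with $f(\gamma b^{-1})\in r$. The pair attached to such a $\gamma$ lies in $E_r\times E_{\omega r}$, so $n_r\le\Phi\,\#E_r\,\#E_{\omega r}$. Using $n_r\le T^2/Q$ and the Cauchy--Schwarz inequality, we obtain
\[
\frac{c_0}{2}\,T\sqrt Q\ \le\ \sum_r\frac{n_r}{\sqrt{T^2/Q}}\ \le\ \sum_r\sqrt{n_r}\ \le\ \sqrt\Phi\sum_r\sqrt{\#E_r\,\#E_{\omega r}}\ \le\ \sqrt\Phi\,\#E.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{SecMain}

\subsection{General setting}\label{SecSetting}
Let $\Lambda$ be a non-arithmetic approximate lattice and let $f(g)=\tr(Bg)$ with $B\ne0$. By Theorem \ref{ThmHru}, $\Lambda$ is commensurable to a non-arithmetic lattice $\Gamma$, which we take to be torsion-free and reduced. Let $F$ be its trace field.

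Suppose that $J$ left translates of $\Lambda$ cover $\Gamma$. Then $J$ left translates of $\Lambda':=\Lambda^2\cap\Gamma$ cover $\Gamma$, so (L1) gives $\#\Lambda'_T\ge c_0T^2$ for large $T$. Moreover, for $a\in\Gamma$ and $m\ge1$, two of the elements $1,a^m,\dots,a^{Jm}$ lie in the same translate of $\Lambda$. Hence
\begin{equation}\label{Power}
b:=a^{jm}\in\Lambda^2\quad\text{for some } 1\le j\le J,\qquad\text{and then}\qquad \Lambda'_T\,b^{\pm1}\subset\Gamma\cap(\Lambda^4)_{4T\|b\|}.
\end{equation}
In view of Proposition \ref{PropKey}, it remains to find $a$ and $\fq$ for which $\sqrt Q$ exceeds $\|b\|$ by a power of $T$.

\subsection{Equidistribution modulo ideals}
In this subsection $F_1$ is a number field, $R_1=\cO_{F_1}[1/q_0]$ for an integer $q_0\geq 1$, and $\cO$ is an $R_1$-order in a quaternion algebra over $F_1$. We are given a homomorphism $\rho$ from $\Gamma$ to the norm one group of $\cO$, with Zariski dense image.

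A non-zero ideal $\fq\subset R_1$ is called \emph{good} if $\cO/\fq\cO\cong M_2(R_1/\fq)$ and $\Gamma$ maps onto $\SL_2(R_1/\fq)$. We write $N\fq$ for the norm of $\fq$ and $d(\fq)=(N\fq)^{o(1)}$ for its number of divisors.

\begin{proposition}\label{PropEqui}
For every $e_0\ge1$ there are $c,C>0$ with the following property. Let $\fq$ be a good ideal in which all primes have exponent at most $e_0$, and let $(N\fq)^3\le T^c$. Let $B'\in\cO$ be non-zero modulo each prime divisor of $\fq$. Then each class modulo $\fq$ contains $\tr(B'\rho(\gamma))$ for at most $Cd(\fq)T^2/N\fq$ elements $\gamma\in\Gamma_T$.
\end{proposition}

\begin{proof}
We have $\#\SL_2(R_1/\fq)\le(N\fq)^3$. So by Lemma \ref{LemCount}, each element of $\SL_2(R_1/\fq)$ has at most $CT^2/\#\SL_2(R_1/\fq)$ preimages in $\Gamma_T$. It remains to show that the proportion of $g\in\SL_2(R_1/\fq)$ with $\tr(B'g)=r$ is at most $Cd(\fq)/N\fq$.

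Consider a prime power $\fp^e$ and put $N=N\fp$. After multiplying $B'$ on both sides by elements of $\SL_2(R_1/\fp^e)$, we may assume that it is diagonal with a unit as its first entry. Then $g_{22}$ determines $g_{11}$, and hence the product $g_{12}g_{21}$. Sorting by the valuation of $g_{12}$ shows that a given product has at most $(e+1)N^e$ factorizations. So there are at most $(e+1)N^{2e}$ solutions, among $N^{3e}(1-N^{-2})$ elements. The claim follows from the Chinese remainder theorem, with $C=\zeta_{F_1}(2)$.
\end{proof}

\subsection{The transcendental case}
Assume that $F$ is not a number field. Then some $a\in\Gamma$ has transcendental trace $\tau$. This element is hyperbolic, and after replacing it by a conjugate we may assume that it is admissible. Let $R\subset k$ be the ring generated by the entries of $\Gamma$ and $B$.

In a proper algebraic subgroup of $\SL_2(\overline\bQ)$, the $60$th powers generate a metabelian group. By Dickson's classification the same holds in a proper subgroup of $\SL_2(\mathbb F_p)$, for $p$ prime. So all these groups satisfy one non-trivial law. Since $\Gamma$ contains a non-abelian free group, this law has a value $w\ne1$ in $\Gamma$. Let $r\in R$ be the product of a non-zero entry of $w-1$ and a non-zero entry of $B$.

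As $\tau$ is transcendental, Chevalley's theorem shows that all but finitely many algebraic numbers are of the form $\pi(\tau)$ for a homomorphism $\pi:R[1/r]\to\overline\bQ$. We can therefore fix $m$ and $\pi$ with $\pi(\tau)=2\cos(\pi/2m)$, so that $\pi(u_{2m}(\tau))=0$. The image of $\pi$ lies in a ring $R_1=\cO_{F_1}[1/q_0]$ as above, in which $\pi(r)$ is a unit.

By the choice of $r$, the group $\pi(\Gamma)<\SL_2(R_1)$ is Zariski dense. For the same reason, every prime $\fp\subset R_1$ of degree one is good, and $\pi(B)\not\equiv0\pmod\fp$.

Let $b=a^{jm}$ be as in \eqref{Power}; it does not depend on $T$. Let $c$ be the constant of Proposition \ref{PropEqui} for $e_0=1$. For large $T$ the prime ideal theorem provides a prime $\fp$ of degree one with $T^{c/3}/2\le N\fp\le T^{c/3}$. The ideal $\fq:=R\cap\pi^{-1}(\fp)$ contains $u_{2jm}(\tau)$, since $u_{2m}$ divides $u_{2jm}$.

Proposition \ref{PropEqui}, applied to $B'=\pi(b^{-1}B)$, verifies the hypothesis of Proposition \ref{PropKey} with $Q=N\fp/C$. We conclude that
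\[
\#f\big((\Lambda^4)_{4T\|b\|}\big)\ge T^{1+c/6-o(1)},
\]
which proves Part (ii) in this case.

\subsection{The algebraic case}
Assume now that $F$ is a number field, and let $A=F[\Gamma]$. Write $B=\sum x_iB_i$, where the $B_i\in A$ are non-zero and the $x_i\in k$ are linearly independent over $F$. For $\gamma\in\Gamma$ the value $f(\gamma)$ determines $\tr(B_1\gamma)\in F$. Since we only count values on subsets of $\Gamma$, we may assume that $B\in A$.

Choose $q_0$ and an order $\cO\subset A$ over $R:=\cO_F[1/q_0]$ which contains $\Gamma$ and $B$. Since $\Gamma$ is reduced, the strong approximation theorem \cite{Weisfeiler} allows us to enlarge $q_0$ so that every non-zero ideal of $R$ is good. We also arrange that $B$ is non-zero modulo every prime of $R$.

Let $\cV$ consist of the archimedean places and the places dividing $q_0$. It contains every place at which $\Gamma$ is unbounded. Take $a_0$ as in Lemma \ref{LemTakeuchi}, with eigenvalues $\theta^{\pm1}$, and put
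\[
\ell:=\log\max(|\theta|,|\theta|^{-1}),\qquad h:=\sum_{v\in\cV}\log\max(|\theta|_v,|\theta|_v^{-1}).
\]
Since $F_{v_0}=k$, the term of $h$ at $v_0$ equals $\ell$. The lemma thus says that
\begin{equation}\label{Gap}
h>\ell>0.
\end{equation}
This is the only point at which non-arithmeticity enters in the present case.

The ideals generated by $u_j(\tr a_0^n)$ have large norm, but they might be divisible by high powers of primes. We remove this difficulty by perturbing $a_0^n$.

\begin{lemma}[Sieve]\label{LemSieve}
There is $C_1>0$ with the following property. Let $\cU$ be a finite set of polynomials $u_j$ with $j\ge2$, and let $\delta>0$. Then there are $e_0$ and $C_2$ such that for every large $n$ there is an admissible $a\in\Gamma$ satisfying the two conditions below.
\begin{enumerate}[(a)]
\item $\|a\|\le e^{(\ell+2\delta)n}$.
\item For each $u\in\cU$, the element $u(\tr a)$ lies in an ideal $\fq\subset R$ in which all primes have exponent at most $e_0$, and
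\[
e^{(h-C_1\delta)n\deg u}\le N\fq\le e^{C_2n}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be a large constant, to be fixed in Step 1, such that all $u\in\cU$ are separable modulo all primes of norm larger than $Z$. Let $\cV'$ be the union of $\cV$ and the primes of norm at most $Z$.

Let $\cP$ be the space of polynomial functions on $A^1$ of degree at most $\max_{\cU}\deg u$, and let $s=\dim\cP$. Since $\Gamma$ is Zariski dense, we can choose inductively an arbitrarily large finite set $Y\subset\Gamma$ such that evaluation at any $s$ points of $Y$ is injective on $\cP$. We put $S:=e^{\delta n}$ and
\[
a:=a_0^n\,g\,y,
\]
where $g\in\Gamma_S$ and $y\in Y$ are uniformly distributed and independent. Then (a) holds for large $n$.

\emph{Step 1: primes outside $\cV'$.} Let $c$ be the constant of Proposition \ref{PropEqui} for exponents at most $2$. Let $\fp\notin\cV'$ satisfy $(N\fp)^6\le S^c$. By Hensel's lemma, $u\in\cU$ has at most $\deg u$ roots modulo $\fp^2$. Proposition \ref{PropEqui} with $B'=ya_0^n$, together with (L1), shows that $u(\tr a)\in\fp^2$ with probability at most $C\deg u/(N\fp)^2$. Here $C$ does not depend on $Z$, $Y$ or $n$.

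We fix $Z$ so large that the sum of these bounds over $u$ and $\fp$ is less than $1/3$. With probability at least $2/3$, no $u(\tr a)$ is then divisible by the square of such a prime.

\emph{Step 2: places in $\cV'$.} Let $\|\cdot\|_v$ be the maximum norm with respect to a fixed basis of $A$. For $x\in A^1(F_v)$ consider the polynomial function $y\mapsto u(\tr xy)$. Its norm in $\cP\otimes F_v$ is at least $c\|x\|_v^{\deg u}$. Indeed, the function is never zero, which settles the case of bounded $x$ by compactness. If $x\to\infty$, then after rescaling it converges along a subsequence to $(\tr x_\infty y)^{\deg u}$ with $x_\infty\neq0$, and this is again non-zero.

By the choice of $Y$ there is thus $c'>0$, independent of $x$, such that
\begin{equation}\label{Generic}
|u(\tr xy)|_v\ge c'\|x\|_v^{\deg u}
\end{equation}
for all but fewer than $s$ elements $y\in Y$. Similarly, if $B$ is singular, then $xy$ preserves the image of $B$ for fewer than $s$ elements $y\in Y$.

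We fix $Y$ with $\#Y>3s(\#\cU\cdot\#\cV'+1)$ and apply this to $x=a_0^ng$. With probability at least $2/3$, \eqref{Generic} holds for all $u\in\cU$ and $v\in\cV'$, and $a$ does not preserve the image of $B$ if $B$ is singular.

\emph{Step 3: conclusion.} Choose $a$ with the properties of both steps. By (L3), for $v\in\cV$ we have
\[
\|x\|_v\ge c\max(|\theta|_v,|\theta|_v^{-1})^n\,S^{-C},
\]
where the exponent $C$ depends only on $\Gamma$. For $v\in\cV'\setminus\cV$ we have $\|x\|_v\ge c$. Also $\|x\|\to\infty$ is forced when $\delta$ is small; in any case $u(\tr a)\neq 0$ by \eqref{Generic}.

Let $\fq$ be the part of the ideal $u(\tr a)R$ which is prime to $\cV'$. The product formula and \eqref{Generic} give
\[
N\fq=\prod_{v\in\cV'}|u(\tr a)|_v\ \ge\ e^{(h-C_1\delta)n\deg u}
\]
for large $n$, where $C_1$ depends only on $\Gamma$ and $\cV$. By (L3) we also have $N\fq\le e^{C_2n}$.

Primes with $(N\fp)^6\le S^c$ have exponent at most $1$ in $\fq$. Every other prime has exponent at most $6C_2/(c\delta)$. This proves (b).

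It remains to ensure that $a$ is hyperbolic. The function $y\mapsto(\tr xy)^2-4$ is a non-zero polynomial of degree $2$. We may assume that $\cP$ contains the polynomials of degree $2$ and that $Y$ was enlarged by a further $3s$ elements. Then Step 2 also gives $\tr a\ne\pm2$, so $a$ is hyperbolic and hence admissible.
\end{proof}

\begin{proof}[Proof of Part (ii) in the algebraic case]
By \eqref{Gap} we can fix $\delta>0$, $\kappa>0$ and $m\ge1$ such that
\begin{equation}\label{Choice}
\big(m'-\tfrac12\big)(h-C_1\delta)\ \ge\ m'(\ell+3\delta)+\kappa\qquad\text{for all } m'\ge m.
\end{equation}
Apply Lemma \ref{LemSieve} to $\cU=\{u_{2jm}\mid1\le j\le J\}$. This fixes $e_0$ and $C_2$. Let $c$ be the constant of Proposition \ref{PropEqui} for this $e_0$.

Let $X$ be large and put $n:=\lfloor\eta\log X\rfloor$, where $\eta>0$ is a small constant. Let $a$ be the element given by the lemma. Let $b=a^{m'}$ with $m'=jm$ be as in \eqref{Power}, and let $\fq$ be the ideal attached to $u_{2m'}$, which has degree $2m'-1$. For large $n$ we have $4\|b\|\le e^{m'(\ell+3\delta)n}$, so \eqref{Choice} yields
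\[
\sqrt{N\fq}\ \ge\ 4\|b\|\,e^{\kappa n}.
\]

Put $T:=X/(4\|b\|)$. If $\eta$ is small enough, then $T\ge X^{1/2}$, $a\in\Gamma_T$ and $(N\fq)^3\le T^c$. Proposition \ref{PropEqui} with $B'=b^{-1}B$ then verifies the hypothesis of Proposition \ref{PropKey} with $Q=N\fq\cdot T^{-o(1)}$. Together with \eqref{Power} we obtain
\[
\#f\big((\Lambda^4)_X\big)\ \ge\ T^{1-o(1)}\sqrt{N\fq}\ \ge\ X^{1-o(1)}e^{\kappa n}\ =\ X^{1+\kappa\eta-o(1)}.
\]
This completes the proof of the Main Theorem.
\end{proof}

\section{Variants and refinements}\label{SecVariants}

\subsection{The conjectures of Sarnak and Schmutz}
A subset of $k$ has \emph{bounded clustering} if its intersections with the translates of the unit ball have bounded cardinality. For a lattice $\Gamma$ we put
\[
N_\Gamma(T):=\#\{t\in\tr\Gamma\mid |t|\le T\}.
\]

\begin{corollary}\label{CorLattices}
Let $k$ be a local field of characteristic zero. For a lattice $\Gamma<\SL_2(k)$ the following are equivalent.
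\begin{enumerate}[(i)]
\item $\Gamma$ is arithmetic.
\item $\tr\Gamma$ is contained in a finite union of Meyer sets.
\item $\tr\Gamma$ has bounded clustering.
\item $N_\Gamma(T)=O(T)$.
\item $\liminf_{T\to\infty}\log N_\Gamma(T)/\log T\le1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) of the Main Theorem gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii)$\Rightarrow$(iv)$\Rightarrow$(v) are clear. Since $N_\Gamma(4T)\ge\#\tr(\Gamma_T)$, Part (ii) gives (v)$\Rightarrow$(i).
\end{proof}

The same argument shows that an approximate lattice $\Lambda$ is arithmetic if and only if $\tr(\Lambda^4)$ has bounded clustering.

\subsection{Length spectra}
A hyperbolic element of (complex) translation length $\lambda$ has trace $\pm2\cosh(\lambda/2)$. We thus obtain the following.

\begin{corollary}
Let $M$ be a non-arithmetic orientable hyperbolic manifold of finite volume and dimension $2$ or $3$. There is $\eps>0$ such that, for large $L$, the closed geodesics of length at most $L$ have at least $e^{(1/2+\eps)L}$ distinct lengths if $\dim M=2$, and at least $e^{(1+\eps)L}$ distinct complex lengths if $\dim M=3$. \qed
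\end{corollary}

For arithmetic manifolds the corresponding counts are $O(e^{L/2})$ and $O(e^L)$. So arithmeticity is detected by the exponential growth rate of the length spectrum, counted without multiplicities.

\subsection{The growth exponent}
Proposition \ref{PropKey} with $\fq=R$ shows that every non-zero linear form takes at least $T^{1-o(1)}$ values on $\Gamma_T$, for every lattice $\Gamma$. The exponent $1$ is therefore the smallest possible one, and it is attained only by arithmetic lattices.

\begin{remark}
We do not determine the true exponent for non-arithmetic lattices. Our $\eps$ depends on the spectral gap in \cite{SG} and on the ratio $h/\ell$. The argument also uses that the powers of an element of $\SL_2$ span only a plane, and we make no claim about other groups or about positive characteristic.
\end{remark}

\appendix

\section{Counting in congruence classes}\label{AppCount}

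We use the following theorem of Salehi Golsefidy \cite{SG}. Let $\Delta<\mathrm{GL}_d(\bZ[1/q_0])$ be a finitely generated group whose Zariski closure has perfect identity component, and fix $e_0$. Then the Cayley graphs of the reductions of $\Delta$ modulo $q^{e_0}$ form a family of expanders, where $q$ ranges over the square-free integers prime to $q_0$.

The passage from expansion to lattice point counting is standard. We include it in the form needed above.

\begin{lemma}\label{LemCount}
Let $\rho$ and $\cO$ be as in Proposition \ref{PropEqui}, and let $\Gamma(\fq)$ be the kernel of the reduction of $\rho$ modulo $\fq$. For every $e_0$ there are $c,C>0$ such that, if all primes have exponent at most $e_0$ in $\fq$, then for all $\gamma_0\in\Gamma$ and $T\geq 1$,
\[
\#\big(\Gamma_T\cap\gamma_0\Gamma(\fq)\big)\ \le\ C\Big(\frac{T^2}{[\Gamma:\Gamma(\fq)]}+T^{2-c}\Big).
\]
\end{lemma}

\begin{proof}
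Let $\rho(\Gamma)$ act on the free $\bZ[1/q_0]$-module $\cO$ by left multiplication. Its Zariski closure is a subgroup of a product of copies of $\SL_2$ which surjects onto each factor, so it has semisimple identity component. Each of our ideals $\fq$ divides $q^{e_0}$ for a square-free $q$ prime to $q_0$. Hence the representation $\bigoplus_\fq\ell^2_0(\Gamma/\Gamma(\fq))$ of $\Gamma$ has no almost invariant vectors.

The representation $L^2_0(G/\Gamma)$ of $G$ has none either; see \cite{Bekka} for the non-uniform case. Under this condition, induction from $\Gamma$ to $G$ preserves the absence of almost invariant vectors \cite[Ch.~III, \S1]{Margulis}. So $\bigoplus_\fq L_0^2(G/\Gamma(\fq))$ has no almost invariant vectors.

Let $K<G$ be the standard maximal compact subgroup. By the classification of the spherical unitary representations of $G$, there is $0<c<1$ such that
\[
|\langle g\psi,\psi'\rangle|\le C\|g\|^{-c}\|\psi\|_2\|\psi'\|_2
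\]
for all $K$-invariant $\psi,\psi'\in L^2_0(G/\Gamma(\fq))$, uniformly in $\fq$.

Let $D$ be a compact $K$-bi-invariant identity neighbourhood, and put
\[
\psi_{\gamma_0}(x):=\#\{\gamma\in\gamma_0\Gamma(\fq)\mid x\gamma\in D\}.
\]
This is a $K$-invariant function on $G/\Gamma(\fq)$. It has integral $\vol D$ and is bounded independently of $\fq$ and $\gamma_0$. Separating off its mean value, we get
\[
\sum_{\gamma\in\gamma_0\Gamma(\fq)}\vol\{x\in D\mid g^{-1}x\gamma\in D\}=\langle g\psi_{\gamma_0},\psi_1\rangle\le\frac{C}{[\Gamma:\Gamma(\fq)]}+C\|g\|^{-c}.
\]
Now integrate over $g\in G_{C'T}$, where $C'$ is large in terms of $D$. Each $\gamma\in\Gamma_T\cap\gamma_0\Gamma(\fq)$ contributes $(\vol D)^2$ to the left-hand side. Since $\vol G_T=O(T^2)$, the lemma follows.
\end{proof}

\section{A uniform divisor bound}\label{AppDivisor}

Heights are absolute multiplicative Weil heights.

\begin{lemma}\label{LemDivisor}
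Fix a number field $F_0$, a finite set $\cV$ of its places containing the archimedean ones, and $C>0$. Let $[L:F_0]\le2$, and let $z\neq 0$ be a $\cV$-integer of $L$. Then $z$ has at most $T^{o(1)}$ factorizations $z=xy$ into $\cV$-integers of $L$ of height at most $T^C$. The bound is uniform in $L$ and $z$.
\end{lemma}

\begin{proof}
If there is such a factorization, the ideal generated by $z$ in the ring of $\cV$-integers of $L$ has norm $T^{O(1)}$. Since $[L:\bQ]$ is bounded, the classical divisor bound shows that this ideal has $T^{o(1)}$ divisors. It remains to count the elements $x$ of height at most $T^C$ which generate a given ideal.

There are at most $2\#\cV$ places $w$ of $L$ above $\cV$, and the vector $(\log|x|_w)_w$ lies in a cube of side $O(\log T)$. Cut this cube into $(\log T)^{O(1)}$ unit cubes. If $x$ and $x'$ generate the same ideal and their vectors lie in the same unit cube, then $x/x'$ has bounded height and bounded degree. By Northcott's theorem there are only boundedly many such numbers.
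\end{proof}

\end{document}
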